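\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\oA}{\overline A}
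\newcommand{\oB}{\overline B}
\newcommand{\oD}{\overline D}
\newcommand{\oE}{\overline E}
\newcommand{\oH}{\overline H}
\newcommand{\oL}{\overline L}
\newcommand{\oM}{\overline M}
\newcommand{\oN}{\overline N}
\newcommand{\oP}{\overline P}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Uniform rigidity of preperiodic points over all fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two polarized dynamical systems on a projective variety either have the same preperiodic points, or have all their common preperiodic points on a hypersurface of bounded degree. The bound depends only on degrees and dimensions, and is the same over every field. This gives the uniformity conjectured by DeMarco-Krieger-Ye in every dimension and every characteristic. It follows from a uniform version of Zhang's inequality for arbitrary nef adelic line bundles, which rests on a specialization theorem without error term for vector-valued heights.
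\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety over an algebraically closed field $\K$. An endomorphism $f$ of $X$ is \emph{polarizable} if $f^*L\cong L^{\otimes q}$ with $L$ ample and $q>1$, and $\Prep(f)\subset X(\K)$ denotes the set of points with finite forward orbit. Two such maps which share a Zariski dense set of preperiodic points share all of them. This rigidity theorem is due to Baker-DeMarco~\cite{BD} for $\P^1_\C$, to Yuan-Zhang~\cite{YZ1,YZ2} in characteristic zero, and to Carney~\cite[Theorem 1]{Car} over any field.

The theorem does not say how many preperiodic points can be shared when $\Prep(f)\ne\Prep(g)$. DeMarco-Krieger-Ye~\cite{DKY} conjectured that on $\P^1_\C$ their number is bounded in terms of the degree. We prove such a bound in the full generality of Carney's theorem.

By Fakhruddin~\cite[Corollary 2.2]{Fak}, given polarizable $f$ and $g$ there are embeddings $i_1,i_2:X\to\P^N$ and endomorphisms $F_1,F_2$ of $\P^N$ of degree at least two with $F_1i_1=i_1f$ and $F_2i_2=i_2g$. We say $(X,f,g)$ has \emph{complexity at most $\delta$} if these can be chosen with $N$, $\deg F_1$, $\deg F_2$ and the degree of $(i_1,i_2)(X)$ all at most $\delta$. In products of projective spaces, degrees and hypersurfaces always refer to the Segre embedding.

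\begin{introtheorem}\label{rigidity}
For every $\delta$ there is an integer $D$ with the following property. Let $\K$ be any algebraically closed field, and let $(X,f,g)$ over $\K$ have complexity at most $\delta$. Then the following are equivalent:
\begin{enumerate}
\item $\Prep(f)=\Prep(g)$.
\item Every hypersurface of degree $D$ which contains $\Prep(f)\cap\Prep(g)$ contains $X$.
\end{enumerate}
\end{introtheorem}

For $\P^1_\C$ this was proven in one-parameter families by Mavraki-Schmidt~\cite{MS}, on a dense open set of pairs by DeMarco-Mavraki~\cite{DM1}, for polynomials by Gong-Yap~\cite{GY}, and in general by Ji-Yap~\cite{JY} and DeMarco-Mavraki~\cite{DM2}, whose results cover split maps of $(\P^1_\C)^n$. Sparsity and uniformity in higher dimensional complex families are studied by Gauthier-Taflin~\cite{GT}. The results on $\P^1$ use rigidity properties of Julia sets, and such properties can fail in positive residue characteristic~\cite{GY}. Our proof uses no local dynamics.

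The method is not limited to the diagonal. Let $F=(F_1,\dots,F_l)$ act on $(\P^N)^l$, where the $F_i$ are endomorphisms of degree at least two. Say that a subvariety has \emph{height zero} if its vector-valued canonical height~\cite{YZ2,Car}, taken over a finitely generated field of definition, is numerically trivial. If that field is finite, the height is zero by convention.

\begin{introtheorem}\label{maninmumford}
For every $\delta$ there is an integer $D$ with the following property. Let $F$ be as above, over any algebraically closed field, and let $Z\subset(\P^N)^l$ be an irreducible subvariety. Suppose $N$, $l$, $\deg F_i$ and $\deg Z$ are at most $\delta$. Then there are subvarieties $W_1,\dots,W_s\subset Z$ of height zero such that
\[
Z\cap\Prep(F)\subset W_1\cup\dots\cup W_s\qquad\text{and}\qquad\sum_i\deg W_i\le D.
\]
\end{introtheorem}

The dynamical Bogomolov problem asks for a description of the subvarieties of height zero, and we do not address it. Theorem~\ref{maninmumford} shows that any such description automatically yields a uniform Manin-Mumford theorem. Our constants are not effective.

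\subsection{A uniform essential minimum}
In this paper a \emph{global field} is a number field or the function field of a curve over an arbitrary constant field. For $t\ge0$ put $[t]_K=t$ if $K$ is a function field, and $[t]_K=\min\{t,1\}$ if $K$ is a number field. An \emph{arithmetic variety} is an integral scheme, flat and quasi-projective over $\Lambda=\Z$ or $\Lambda=\F_p$.

Zhang's inequality~\cite{Zha} says that points whose height is well below that of a variety are not Zariski dense in it. We bound the degree of a hypersurface through them.

\begin{introtheorem}\label{uniformzhang}
Let $S$ be an arithmetic variety, and let $Z\subset\P^N_S$ be a closed subscheme which is flat over $S$ with geometrically integral fibers. Let $\oL$ be a nef adelic line bundle on $Z$ whose underlying line bundle is relatively ample. There are constants $c>0$ and $D$ such that for every global field $K$ and every $s\in S(K)$, the set
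\[
\left\{x\in Z_s(\overline K):h_{\oL}(x)<c\,[h_{\oL}(Z_s)]_K\right\}
\]
lies on a hypersurface of degree $D$ which does not contain $Z_s$.
\end{introtheorem}

When $\Lambda=\Z$, the same constants serve for number fields and for function fields of all characteristics.

The uniform Bogomolov theorems of Dimitrov-Gao-Habegger, K\"uhne, Gao-Ge-K\"uhne and Yuan~\cite{DGH,Kuh,GGK,Yua2} begin by proving that a line bundle on a fibered power of the family is big. (For abelian varieties in arbitrary characteristic see Lin-Lu-Yap~\cite{LLY}.) We take the use of fibered powers from these works, but Theorem~\ref{uniformzhang} needs no such bigness. In fact no absolute height gap holds in the setting of Theorem~\ref{rigidity}. On an elliptic curve over $\overline\Q$, take $f(x)=2x$ and $g(x)=2x-P$ with $P$ non-torsion. These maps have no common preperiodic point, yet the sum of their canonical heights equals $\hat h(P)$ at every torsion point, and $\hat h(P)$ can be arbitrarily small.

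\subsection{Specializing vector-valued heights}
Vector-valued heights are adelic line bundles, and they are compared numerically. We write $\oN\preceq\oM$ when $\oM-\oN$ has non-negative intersection with every product of nef adelic line bundles; this is the order of~\cite{YZ2,Car}. Our substitute for bigness is that an inequality between nef classes specializes with no additive error.

\begin{introtheorem}\label{comparison}
Let $\oM$ and $\oN$ be nef adelic line bundles on an arithmetic variety $U$, with $\oN\preceq\oM$. There are a dense open set $U'\subset U$ and a constant $c>0$ such that
\[
h_{\oM}(x)\ge c\,[h_{\oN}(x)]_K
\]
for every global field $K$ and every $x\in U'(K)$.
\end{introtheorem}

For big $\oM$ this is a consequence of the height inequality of Yuan-Zhang~\cite[\S5.3]{YZ}. In general one can add $\epsilon$ times a big class to $\oM$, but the exceptional set then depends on $\epsilon$. The content of the theorem is that a single exceptional set suffices. The proof counts jets against the filtration of sections by successive minima. This filtration was studied by Boucksom-Chen~\cite{BC}, and related to the heights of individual points by Balla\"y~\cite{Bal}.

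\subsection{Outline of paper}
Section~\ref{adelicsec} fixes notation and lists the results we quote. Section~\ref{smallsec} proves three statements about small sections, and Section~\ref{comparisonsec} combines them to prove a more precise form of Theorem~\ref{comparison}. Section~\ref{essminsec} applies this on fibered powers to obtain Theorem~\ref{uniformzhang}. Section~\ref{dynamicssec} deduces Theorems~\ref{rigidity} and~\ref{maninmumford} by specializing to global fields.

\section{Adelic line bundles}\label{adelicsec}

Let $U$ be an arithmetic variety of relative dimension $d$ over $\Lambda$. As in~\cite{Car}, a \emph{nef adelic line bundle} $\oL$ on $U$ is a limit, in the boundary topology, of nef $\Q$-line bundles $\oL_j$ on projective models $\cX_j$ of $U$, Hermitian if $\Lambda=\Z$. These are called strongly nef in~\cite{YZ}, our reference for this section. We write $\wt L$ for the geometric part of $\oL$, obtained by restricting the models to the generic point of $\Spec\Lambda$. If $\Lambda=\F_p$ then $\wt L=\oL$.

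There are geometric intersection numbers $\wt L_1\cdots\wt L_d$, and for $\Lambda=\Z$ also arithmetic ones $\oL_0\cdots\oL_d$. Both are limits of the numbers on models. They are non-negative on nef classes and do not change when $U$ shrinks.

If $K$ is a global field, let $T$ be $\Spec\cO_K$ or the regular projective curve with function field $K$. A point $x\in U(K)$ extends to maps $T\to\cX_j$, and $h_{\oL}(x)$ is the limit of the degrees of the $\oL_j$ on $T$, divided by $[K:\Q]$ for a number field. This includes the case where $\Lambda=\Z$ and $K$ has positive characteristic. Heights of algebraic points and of subvarieties are normalized in the usual way.

\subsection{Coordinates}
Call $U$ \emph{standard} if it is given as a closed subscheme of an affine space over $\Lambda$, with coordinates $t_1,t_2,\dots$, and $(t_1,\dots,t_d):U\to\A^d_\Lambda$ is \'etale. Every arithmetic variety has a standard dense open subset on which finitely many given line bundles are trivial. On such a $U$ we take all models normal, and regard adelic line bundles as \emph{adelic divisors}, that is, as limits $\oD$ of arithmetic $\Q$-Cartier divisors $\oD_j$ supported outside $U$.

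For each place $v$ of a global field $K$, such a divisor has a continuous Green's function $g_{D,v}$ on $U(\C_v)$. At non-archimedean places it vanishes on integral points. We have $h_{\oD}(x)=\sum_vn_vg_{D,v}(x)$, where the $n_v$ are the weights in the product formula. A regular function $\phi$ is a \emph{small section} of $\oD$ if $\log|\phi|_v\le g_{D,v}$ for all $v$. When $\Lambda=\Z$, we write $\oD+\lambda$ for the result of adding $\lambda\in\mathbb R$ to the archimedean Green's function.

Let $\oA_i$ be the divisor with Green's functions $\log^+|t_i|_v$. Let $\oB$ be the one with Green's functions $\max_i\log^+|t_i|_v$, taken over all coordinates and increased by $1$ at archimedean places. These are nef and effective, and we assume they are defined on every $\cX_j$. Since $\oB$ is a boundary divisor, there are rational $\epsilon_j\to0$ with
\begin{equation}\label{cauchy}
-\epsilon_j\oB\le\oD_{j'}-\oD_j\le\epsilon_j\oB\qquad(j\le j'\le\infty),
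\end{equation}
where $\oD_\infty=\oD$ and $\le$ refers to effectivity. For $I\subset\{1,\dots,d\}$ write $\oA_I=\prod_{i\in I}\oA_i$, and similarly $\wt A_I$.

\subsection{Quoted results}
We use the following facts.

\emph{Projection formula.} Let $\pi:U'\to U$ be dominant of relative dimension $m$, and let $\oL$ be nef on $U'$. The product of $\oL^m$ with the pullback of a top intersection on $U$ equals that intersection number times the degree of $\oL$ on the generic fiber. In particular, every intersection number containing $\oA_i^2$ vanishes.

\emph{Deligne pairing} \cite[Theorem 4.1.3]{YZ}, \cite[\S3]{Car}. If $\pi$ is projective and flat and $U$ is normal, then $\oE=\langle\oL,\dots,\oL\rangle$, with $m+1$ entries, is nef on $U$. It commutes with base change. Intersecting $\oE$ with classes on $U$ is the same as intersecting $\oL^{m+1}$ with their pullbacks.

\emph{Siu's inequality.} If $P$ and $Q$ are nef on a projective variety of dimension $n$ over a field and $P^n>nP^{n-1}Q$, then $P-Q$ is big.

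\emph{Yuan's inequality} \cite[Theorem 2.2]{Yua1}. For ample Hermitian line bundles $\oM,\oN$ on a projective arithmetic variety of relative dimension $n$ over $\Z$,
\[
\chi_{\sup}\big(k(\oM-\oN)\big)\ge\frac{\oM^{n+1}-(n+1)\oM^n\oN}{(n+1)!}\,k^{n+1}+o(k^{n+1}).
\]
Here $\chi_{\sup}$ is the logarithm of the volume of the unit ball of the supremum norm divided by the covolume of the lattice of sections.

\emph{Hilbert-Samuel formula} \cite[\S5.2]{YZ}. Let $\Lambda=\Z$ and let $\oD$ be nef. The logarithm of the number of small sections of $k\oD$ is $\oD^{d+1}k^{d+1}/(d+1)!+o(k^{d+1})$. These sections span a lattice of rank $r=O(k^d)$. By~\cite{GS}, the same logarithm equals $\sum_i\max\{-\log\mu_i,0\}+O(r\log 2r)$, where the $\mu_i$ are the successive minima. Thus, if $E_k(\oD,\lambda)$ denotes the $\Q$-span of the small sections of $k(\oD-\lambda)$,
\begin{equation}\label{HS}
\lim_{k\to\infty}\frac1{k^d}\int_0^\infty\dim_\Q E_k(\oD,\lambda)\,d\lambda=\frac{\oD^{d+1}}{(d+1)!}.
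\end{equation}

\emph{Zhang's inequality} \cite{Zha}, \cite[\S5.3]{YZ}. If moreover $\wt D^d>0$, the essential minimum of $h_{\oD}$ on $U(\overline\Q)$ is at least $\oD^{d+1}/((d+1)\wt D^d)$.

Throughout, $k$ is taken large and sufficiently divisible. The next lemma is a variant of an argument in~\cite{YZ2} and~\cite[\S6]{Car}.

\begin{lemma}\label{specialization}
Let $\oH$ be nef on an arithmetic variety $U$ of positive Krull dimension. Suppose $h_{\oH}$ vanishes on all points of $U$ over number fields and over function fields with finite constant field. Then $\oH$ is numerically trivial.
\end{lemma}

\begin{proof}
Given finitely many nef classes to test against, shrink $U$ so that it is standard and they are all adelic divisors on it. Each is at most a multiple of $\oB$, so it suffices to test against $\oB$.

Suppose $d\ge1$ and $\wt H\wt B^{d-1}>0$. Then $(H_j-\epsilon_jB)B^{d-1}>0$ for some $j$. Intersecting general members of the free linear system $|B|$ over $\overline\Q$ or $\overline\F_p$, we find a curve meeting $U$ on which $H_j-\epsilon_jB$ has positive degree. By~\eqref{cauchy}, $h_{\oH}$ is positive at the generic point of this curve if $\Lambda=\F_p$, and is unbounded on its algebraic points if $\Lambda=\Z$. Both are excluded, so $\wt H$ is numerically trivial.

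If $\Lambda=\Z$, the essential minimum of $\oB+a\oH$ and the number $(\wt B+a\wt H)^d$ are therefore independent of $a>0$. By Zhang's inequality $(\oB+a\oH)^{d+1}$ is bounded, and so $\oH\,\oB^d=0$.
\end{proof}

\section{Small sections}\label{smallsec}

In this section $U$ is standard. For $x\in U(K)$ and $I\subset\{1,\dots,d\}$, let $V(x,I)$ be the irreducible component through $x$ of the locus $\{t_i=t_i(x):i\in I\}$ in $U_K$. It is smooth of dimension $d-|I|$, and the functions $t_i-t_i(x)$ with $i\le d$, $i\notin I$ are local parameters at $x$.

\subsection{Points of negative height}

\begin{lemma}\label{vanishing}
Let $K$ be a global field, $x\in U(K)$ and $V=V(x,I)$. Let $\oD$ be an adelic divisor, and let $c_v$ be real numbers, almost all zero, with $h_{\oD}(x)+\sum n_vc_v<0$. There is $\eta\in(0,1]$ such that every $\phi\in\cO(V)$ satisfying
\[
\log|\phi|_v\le k(g_{D,v}+c_v)\quad\text{on }V(\C_v)\text{ for all }v
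\]
has $\ord_x\phi\ge\eta k$.
\end{lemma}

\begin{proof}
Write $h_{\oD}(x)+\sum n_vc_v=-2\gamma$. Let $\Sigma$ be the finite set of places which are archimedean, or have $c_v\ne0$, or at which $x$ is not integral. Let $a_\alpha\in K$ be a non-zero Taylor coefficient of $\phi$ at $x$.

For $v\notin\Sigma$, Hensel's lemma lifts the open unit polydisc in the local parameters to integral points of $V$. There $g_{D,v}=0$, so $|a_\alpha|_v\le1$. For $v\in\Sigma$, a polydisc $\Delta_v$ of some radius $\rho<1$ lifts to $V$. By continuity we can choose $\rho$, independently of $\phi$ and $k$, so that $\sum_{v\in\Sigma}n_v(\sup_{\Delta_v}g_{D,v}+c_v)\le-\gamma$. The product formula and Cauchy's estimate give
\[
0=\sum_vn_v\log|a_\alpha|_v\le-\gamma k+|\alpha|\log(1/\rho)\sum_{v\in\Sigma}n_v.\qedhere
\]
\end{proof}

\subsection{Varieties of height close to zero}
Let $T_0$ be $\Spec\Z$ or the projective line over a field, and let $K_0$ be its function field. In the second case, adding a real number $\lambda$ to a divisor on a $T_0$-scheme means adding $\lambda$ times the fiber over $\infty$, and small sections are simply sections.

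\begin{lemma}\label{flat}
Let $\cV$ be integral, projective and flat over $T_0$, of relative dimension $n$. Let $\oM,\oN$ be nef $\Q$-line bundles on $\cV$, Hermitian if $T_0=\Spec\Z$, and let $\lambda,\epsilon>0$. For $k$ large and sufficiently divisible, the $K_0$-span of the small sections of $k(\oM-\oN+\lambda)$ has codimension at most
\[
\left(\frac{\oM^n(\oM+\oN)}{\lambda}+\epsilon\right)\frac{k^n}{n!}
\]
in $H^0(\cV_{K_0},k(M-N))$.
\end{lemma}

\begin{proof}
Let $r$ be the dimension of this space, and let $M^n$ be the degree on $\cV_{K_0}$. Since $N$ is nef, $r\le M^nk^n/n!+o(k^n)$. Hence we may assume $M^n>0$. We claim that there is a basis $\phi_1,\dots,\phi_r$, with $\phi_i$ a small section of $k(\oM-\oN)-e_i$, such that
\begin{equation}\label{slopesum}
\sum_ie_i\ge-\left(\oM^n\oN+\epsilon'\right)\frac{k^{n+1}}{n!},
\end{equation}
where $\epsilon'>0$ is given in advance. To prove this we may add the same small ample class to $\oM$ and $\oN$, approximate the metrics uniformly, and rescale. So assume that both are ample line bundles.

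Over $\Z$, the claim follows from Yuan's inequality and Minkowski's second theorem. Over $\P^1$, let $\pi:\cV\to\P^1$ be the structure map, and take the basis from a splitting $\pi_*(kM-kN)=\bigoplus\cO(e_i)$. After rescaling, there are a divisor $H\in|N|$ and a section of $N$ which is not a zero divisor on $H$. For $0\le i<k$, the cokernel of
\[
\pi_*(kM-(i+1)N)\longrightarrow\pi_*(kM-iN)
\]
embeds in $\pi_*((kM-iN)|_H)$. Its Euler characteristic is therefore at most $h^0(H,kM)=\oM^n\oN k^n/n!+o(k^n)$. Also $\chi(\pi_*(kM))\ge0$ for large $k$, by Serre vanishing. Summing over $i$ proves~\eqref{slopesum}.

Intersecting the effective divisor of $\phi_i$ with $\oM^n$ gives $e_iM^n\le k\oM^{n+1}$. So the positive $e_i$ have sum at most $\oM^{n+1}k^{n+1}/n!+o(k^{n+1})$. Together with~\eqref{slopesum}, this gives the stated bound for the number of $i$ with $e_i<-\lambda k$.
\end{proof}

\subsection{Removing a base direction}
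Now let $\Lambda=\Z$.

\begin{definition}
A point $x\in U(\overline\Q)$ is \emph{free} for an adelic divisor $\oD$ if, for every $\eta>0$, some multiple $k\oD$ has a small section $\phi$ with $\ord_x\phi<\eta k$.
\end{definition}

By Lemma~\ref{vanishing}, a free point satisfies $h_{\oD}(x)\ge0$. The next result allows the coefficient of $\oA_i$ to be lowered without losing any free points.

\begin{proposition}\label{lowering}
Let $\oP$ be nef and let $\oA=\oA_i$ for some $i\le d$. Suppose $\wt P^d=0$ and $\wt P^{d-1}\wt A>0$. Let $b_0,b_1>0$ be rational and let $0<\lambda_0<\lambda_1$. If $x$ is free for $\oP+b_1\oA-\lambda_1$, then $x$ is free for $\oP+b_0\oA-\lambda_0$.
\end{proposition}

\begin{proof}
Write $u=t_i$, and let $w$ denote the other $d-1$ \'etale coordinates. For rational $b>0$ put $E_k(b,\lambda)=E_k(\oP+b\oA,\lambda)$. Let $\rho_k(b,\lambda)$ be the dimension of its span over $\Q(u)$, inside the function field of $U$. This is non-decreasing in $b$.

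\emph{Step 1: a vector bundle on $\P^1$.} Given $k$, the hypotheses allow us to choose $j$ with
\[
\big(k(P_j+\epsilon_jB)-A\big)\cdot P_j^{d-1}<0
\]
on $\cX_{j,\Q}$. Let $\cH=u_*\cO(\lfloor k(P_j+\epsilon_jB)\rfloor)$, a vector bundle on $\P^1_\Q$. Since $P_j$ is nef, $H^0(\cH(-1))=0$. So every subbundle of $\cH$ is a sum of line bundles of degree at most zero.

By~\eqref{cauchy} we have $E_k(b,\lambda)\subset H^0(\cH(bk))$. This gives the first of the inequalities
\begin{equation}\label{sandwich}
\begin{aligned}
\dim E_k(b,\lambda)&\le(bk+1)\rho_k(b,\lambda),\\
\dim E_k(b+a,\lambda)&\ge(ak+1)\rho_k(b,\lambda)\qquad(a=1,2,\dots).
\end{aligned}
\end{equation}
The second holds because $1,u,\dots,u^{ak}$ are small sections of $ak\oA$. It shows in particular that $\rho_k(b_1,0)\le C_1k^{d-1}$ for a constant $C_1$.

\emph{Step 2: the rank is asymptotically independent of $b$.} Since $\oA^2=0$, we have $(\oP+b\oA)^{d+1}/(d+1)!=\kappa_0+\kappa b$ with $\kappa_0,\kappa\ge0$. Put
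\[
R_k(b)=k^{1-d}\int_0^\infty\rho_k(b,\lambda)\,d\lambda.
\]
By~\eqref{HS}, the first inequality in~\eqref{sandwich} gives $\liminf R_k(b)\ge\kappa$. The second gives $\limsup R_k(b)\le(\kappa_0+\kappa b+\kappa a)/a$ for every $a$. Hence $R_k(b)\to\kappa$ for every $b>0$.

Fix $\lambda'\in(\lambda_0,\lambda_1)$. It follows that for each $b\le b_1$ there are numbers $\tau_k\in[\lambda_0,\lambda']$ with
\begin{equation}\label{samerank}
\rho_k(b_1,\tau_k)-\rho_k(b,\tau_k)=o(k^{d-1}).
\end{equation}

\emph{Step 3: many sections of low order.} Fix $\eta>0$. Choose a small section $\phi$ of some $k_0(\oP+b_1\oA-\lambda_1)$ with $\ord_x\phi\le\eta k_0/2$. Since $(\wt P+b_1\wt A)^d>0$, Siu's inequality shows that $P_j-\epsilon_jB+b_1A$ is big on $\cX_{j,\Q}$ for large $j$. Clearing denominators, we find $\sigma\ne0$, $l\ge1$ and $C_2>0$ such that $\sigma$ and all $\sigma w_\nu$ are small sections of $l(\oP+b_1\oA+C_2)$.

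For a sufficiently small rational $\theta\in(0,\eta]$, put
\[
\psi=\phi^{(1-l\theta)k/k_0}\sigma^{\theta k}.
\]
Then $\ord_x\psi\le\eta k$, and $\psi w^\alpha\in E_k(b_1,\lambda')$ for all $|\alpha|\le\theta k$. These functions are linearly independent over $\Q(u)$, and there are at least $(\theta k)^{d-1}/(d-1)!$ of them.

\emph{Step 4: conclusion.} Choose a positive rational $b\le\min\{b_0,b_1\}$ with
\begin{equation}\label{choiceb}
C_1b<\frac{\eta\,\theta^{d-1}}{2(d-1)!}.
\end{equation}
We show that for large $k$, some element of $E_k(b,\tau_k)$ has order less than $3\eta k$ at $x$. One of the small sections spanning this space then has the same property, and it is a small section of $k(\oP+b_0\oA-\lambda_0)$. As $\eta$ is arbitrary, this will prove the proposition.

Suppose there is no such element. Put $\rho=\rho_k(b,\tau_k)$, and let $\cF\subset\cH$ be the saturated subbundle whose generic fiber is spanned by $E_k(b,\tau_k)$. Choosing $\rho$ elements of $E_k(b,\tau_k)$ which are independent over $\Q(u)$ gives a subsheaf $\cF'\cong\cO(-bk)^\rho$ of $\cF$. Since $\deg\cF\le0$,
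\begin{equation}\label{length}
\operatorname{length}(\cF/\cF')\le\rho bk\le C_1bk^d.
\end{equation}

Let $\varpi\in\Q[u]$ be the minimal polynomial of $u(x)$, and let $O=\Q[u]_{(\varpi)}$. Let $G\subset\cH_O$ be the free $O$-module on the functions $\psi w^\alpha$, and put $G'=G\cap\cF_O$. Then $G'$ is saturated in $G$. By~\eqref{samerank}, for large $k$,
\[
\rank G'\ge\frac{(\theta k)^{d-1}}{2(d-1)!}.
\]
A non-zero element of $G$ has the form $\varpi^e\psi Q$, where $Q\in O[w]$ has degree at most $\theta k$ and is not divisible by $\varpi$. Setting $u=u(x)$ in $Q$ gives a non-zero polynomial in $w$, so $\ord_xQ\le\theta k$. The element therefore has order at most $e+2\eta k$ at $x$.

On the other hand, every element of $\cF'_O$ has order at least $3\eta k$. Thus $G'\cap\cF'_O\subset\varpi^{\lceil\eta k\rceil}G'$, and $\cF_O/\cF'_O$ has length at least $\eta k\rank G'$. This contradicts~\eqref{choiceb} and~\eqref{length}.
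\end{proof}

\section{Comparison of heights}\label{comparisonsec}

We prove Theorem~\ref{comparison} in a form which assumes only that certain intersection numbers vanish.

\begin{proposition}\label{main}
Let $U$ be standard, let $\oM,\oN$ be nef adelic divisors on $U$, let $I\subset\{1,\dots,d\}$, and put $n=d-|I|$. Suppose that:
\begin{enumerate}
\item[(a)] $\wt M^n\wt A_I>0$, and $\wt M^{d-|J|}\wt A_J=0$ for every $J\subsetneq I$.
\item[(b)] $\wt M^n\wt N\wt A_{I\setminus\{i\}}=0$ for every $i\in I$.
\item[(c)] If $\Lambda=\Z$ and $\oM^{n+1}\oA_I=0$, then $\oM^n\oN\,\oA_I=0$.
\end{enumerate}
Then there are a dense open $U'\subset U$ and $c>0$ such that $h_{\oM}(x)\ge c\,[h_{\oN}(x)]_K$ for every global field $K$ and every $x\in U'(K)$.
\end{proposition}

There are two cases. Each produces an open set and a constant, and we take the intersection of the open sets and the smaller constant.

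\subsection{Fibers of height zero}
Here we treat all function fields $K$, and also all number fields if $\oM^{n+1}\oA_I=0$.

We first choose the open set. Intersection with $\wt A_I$ computes degrees on the generic fiber of $t_I=(t_i)_{i\in I}:\cX_j\to(\P^1_\Lambda)^I$. By (a) and Siu's inequality, there is an integer $a\ge1$ such that $aM_j-N_j-2B$ is big on this fiber for all large $j$. Put $\oD=a\oM-\oN$. Fix such an index $j_0$, large enough that $D_j\ge D_{j_0}-B$ for all $j\ge j_0$.

Some multiple $l(D_{j_0}-2B)$ has a non-zero section $\sigma$ on the generic fiber of $t_I$. After multiplying by a non-zero element of $\Lambda[t_I]$, it is a section over $t_I^{-1}(\A^I_\Lambda)$. In particular $\sigma\in\cO(U)$, and we put $U'=\{\sigma\ne0\}$. We will show that
\[
h_{\oN}(x)\le a\,h_{\oM}(x)\qquad\text{for }x\in U'(K).
\]

Let $V=V(x,I)$, and let $\cV_j$ be its closure in $\cX_j\times_\Lambda T$. We claim that
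\begin{equation}\label{fiberzero}
\lim_{j\to\infty}\oM_j^n(\oM_j+\oN_j)\cdot\cV_j=0.
\end{equation}
The function $t_i-t_i(x)$ is a small section of the nef divisor $\oA_i+\overline C_i$, where $\overline C_i$ is an effective (arithmetic) divisor on $T$ depending only on $x$. Impose the equations $t_i=t_i(x)$ one at a time, keeping at each stage the component through $x$. Each step lowers the dimension by one. All discarded components and archimedean terms contribute non-negatively to intersections with nef classes. Hence the number in~\eqref{fiberzero} is at most
\[
\oM_j^n(\oM_j+\oN_j)\prod_{i\in I}(\oA_i+\overline C_i)\cdot(\cX_j\times_\Lambda T).
\]
This is a linear combination, with coefficients independent of $j$, of the geometric numbers $M_j^n(M_j+N_j)A_{I\setminus\{i\}}$ and, only when $K$ is a number field, of $\oM_j^n(\oM_j+\oN_j)\oA_I$. Here we use that $\cX_j$ is flat over $\Lambda$, so that its geometric intersection numbers are the same in every characteristic. By (a), (b) and (c) all these numbers tend to zero, which proves~\eqref{fiberzero}.

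Suppose now that $h_{\oD}(x)<0$. Fix a finite map from $T$ to $T_0=\Spec\Z$ or $\P^1$. For any $\epsilon>0$ we have $\oD_j\le\oD+\epsilon\oB$ when $j$ is large. Apply Lemma~\ref{vanishing} to $\oD+\epsilon\oB$ with $\epsilon$ small. We obtain $\lambda>0$ and $\eta\in(0,1]$, \emph{independent of $j$}, such that for large $j$ every small section of $k(\oD_j+\lambda)$ on $\cV_j$ has order at least $\eta k$ at $x$.

Let $w$ denote the \'etale coordinates with index outside $I$. The functions $\sigma^{k/l}w^\alpha$ with $|\alpha|\le k$ are sections of $kD_j$ on the generic fiber of $\cV_j$. Since $\sigma(x)\ne0$, they realize every jet of order at most $k$ at $x$. So the small sections of $k(\oD_j+\lambda)$ span a subspace of codimension at least $(\eta k)^n/n!$. Lemma~\ref{flat} then gives
\[
\lambda\eta^n\le(a\oM_j)^n(a\oM_j+\oN_j)\cdot\cV_j
\]
for all large $j$, contradicting~\eqref{fiberzero}.

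\subsection{Fibers of positive height}
It remains to treat number fields when $\Lambda=\Z$ and $\oM^{n+1}\oA_I>0$. The nef divisor $\oM+\sum_{i\in I}\oA_i$ then has positive top self-intersection. By~\eqref{HS} there is $\lambda>0$ such that some multiple of $\oM+\sum_{i\in I}\oA_i-2\lambda$ has a non-zero small section $\sigma_0$. Every $x\in U(\overline\Q)$ with $\sigma_0(x)\ne0$ is free for this divisor.

For $i\in I$ and positive rational numbers $b_\nu$, condition (a) shows that
\[
\oP=\oM+\sum_{\nu\in I\setminus\{i\}}b_\nu\oA_\nu
\]
satisfies $\wt P^d=0$ and $\wt P^{d-1}\wt A_i>0$. We may therefore apply Proposition~\ref{lowering} once for each $i\in I$. It follows that $x$ is free for $\oM+b\sum_{i\in I}\oA_i-\lambda$, for every rational $b>0$. Thus
\[
h_{\oM}(x)+b\sum_{i\in I}h_{\oA_i}(x)\ge\lambda.
\]
Letting $b\to0$ gives $h_{\oM}(x)\ge\lambda\ge\lambda[h_{\oN}(x)]_K$ wherever $\sigma_0\ne0$. This completes the proof of Proposition~\ref{main}. \qed

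\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{comparison}]
We may assume $U$ is standard and that $\oM,\oN$ are adelic divisors. The inequality $\wt M^{d-|I|}\wt A_I>0$ holds for $I=\{1,\dots,d\}$. Choose $I$ minimal with this property, so that (a) holds. Since $\oN\preceq\oM$, each number in (b) and (c) is at most the number obtained by replacing $N$ with $M$, which is zero. (For $\Lambda=\Z$, geometric intersection numbers are arithmetic ones with the nef constant class $1$ as an extra factor.)
\end{proof}

\begin{cor}\label{samezeros}
Let $K$ be a number field or a function field with finite constant field, and let $X$ be a geometrically integral projective $K$-variety of dimension $m$. Let $\oM,\oN$ be nef adelic line bundles on $X$, with $M$ ample and $(\oM+\oN)^{m+1}=0$. On a dense open subset of $X$, every algebraic point with $h_{\oM}(x)=0$ has $h_{\oN}(x)=0$.
\end{cor}

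\begin{proof}
Apply Proposition~\ref{main} to a standard open subset of an arithmetic model of $X$. For a number field take $I=\emptyset$. For a function field take $t_1$ to be a separating element of $K$, and $I=\{1\}$.
\end{proof}

\section{The essential minimum}\label{essminsec}

We prove Theorem~\ref{uniformzhang}. Let $m$ be the dimension of the fibers. An integral closed subscheme of $S$ is an arithmetic variety over $\Z$ or some $\F_p$, and restricting the models of $\oL$ over it preserves nefness and heights. By noetherian induction, it therefore suffices to prove the theorem over a dense open subset of $S$. So assume $S$ is standard, with \'etale coordinates $t_1,\dots,t_e$.

Let $\oE=\langle\oL,\dots,\oL\rangle$ be the Deligne pairing on $S$. It is the limit of Deligne pairings on flat projective models, and these commute with base change to $T$. Hence for $s\in S(K)$,
\begin{equation}\label{deligne}
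h_{\oE}(s)=(m+1)\,(L^m\cdot Z_s)\,h_{\oL}(Z_s),
\end{equation}
where $L^m\cdot Z_s>0$ does not depend on $s$.

For $r\ge1$ let $Y_r$ be the $r$-fold fibered power of $Z$ over $S$. It is an arithmetic variety of relative dimension $d_r=e+rm$. Let $\oL_{(i)}$ be the pullback of $\oL$ from the $i$-th factor, and put $\oM_{(r)}=\oL_{(1)}+\dots+\oL_{(r)}$. Consider the following collections of subsets $I\subset\{1,\dots,e\}$, the second only for $\Lambda=\Z$:
\[
\mathcal G_r=\left\{I:\wt M_{(r)}^{d_r-|I|}\wt A_I>0\right\},\qquad
\mathcal A_r=\left\{I:\oM_{(r)}^{d_r+1-|I|}\oA_I>0\right\}.
\]
The first contains $\{1,\dots,e\}$, since $L$ is relatively ample. Multiplying by $\oL_{(r+1)}^m$ and using the projection formula, we see that both collections increase with $r$. They are contained in a fixed finite set, so we may choose $r$ with $\mathcal G_r=\mathcal G_{r+1}$ and $\mathcal A_r=\mathcal A_{r+1}$.

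Let $I$ be a minimal element of $\mathcal G_r$, and put $n=d_r-|I|$. Let $\oM=\oM_{(r)}$, and let $\oN$ be the pullback of $\oE$ to $Y_r$. Since $Y_r\to S$ is generically smooth, $t_1,\dots,t_e$ extend to \'etale coordinates on a standard open subset of $Y_r$ on which $M$ and $N$ are trivial.

We check the hypotheses of Proposition~\ref{main}. Condition (a) holds by the choice of $I$. For $i\in I$ we have $I\setminus\{i\}\notin\mathcal G_{r+1}$. Computing on $Y_{r+1}$,
\[
\wt M^n\wt N\wt A_{I\setminus\{i\}}=\wt M_{(r)}^n\wt L_{(r+1)}^{m+1}\wt A_{I\setminus\{i\}}\le\wt M_{(r+1)}^{n+m+1}\wt A_{I\setminus\{i\}}=0,
\]
which is (b). Finally, if $\Lambda=\Z$ and $\oM^{n+1}\oA_I=0$, then $I\notin\mathcal A_{r+1}$. The same computation gives $\oM^n\oN\,\oA_I\le\oM_{(r+1)}^{n+m+1}\oA_I=0$, which is (c).

By Proposition~\ref{main} and~\eqref{deligne}, there are a dense open $U'\subset Y_r$ and $c>0$ such that
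\begin{equation}\label{tuple}
h_{\oL}(x_1)+\dots+h_{\oL}(x_r)\ge rc\,[h_{\oL}(Z_s)]_K
\end{equation}
whenever $s\in S(K)$ and $(x_1,\dots,x_r)\in U'_s(\overline K)$. Here the proposition is applied over a finite extension of $K$. This is harmless, because heights over number fields are absolute and the inequality over function fields is homogeneous.

Choose a form $\Phi$ on $(\P^N_S)^r$ of some multidegree $(D,\dots,D)$ which vanishes on $Y_r\setminus U'$ but not on $Y_r$. After shrinking $S$, it does not vanish identically on any fiber $Z_s^r$. Let $\Sigma\subset Z_s(\overline K)$ be the set in the theorem. By~\eqref{tuple}, $\Phi$ vanishes on $\Sigma^r$. If every form of degree $D$ vanishing on $\Sigma$ also vanished on $Z_s$, then, varying one argument at a time, $\Phi$ would vanish on $Z_s^r$. So some hypersurface of degree $D$ contains $\Sigma$ but not $Z_s$. \qed

\section{Arithmetic dynamics}\label{dynamicssec}

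\subsection{Uniformity over global fields}
Fix $\delta$, and consider all pairs $(F,Z)$ as in Theorem~\ref{maninmumford}. Geometrically integral subvarieties of bounded degree in a projective space have only finitely many Hilbert polynomials, independently of the field~\cite[Exp.~XIII, \S6]{SGA6}. Hence these pairs are parametrized by a scheme of finite type over $\Z$, carrying a flat universal family.

Stratify the parameter scheme by finitely many affine arithmetic varieties $S$ over which each $F_i$ is given by homogeneous polynomials. On each, Tate's limiting argument produces a nef $F_i$-invariant adelic extension of $\cO(1)$ on $\P^N_S$; see~\cite[\S6.1]{YZ} or~\cite[\S4.1]{Car}. The sum of their pullbacks to $(\P^N_S)^l$ induces the canonical height $h_F=\sum_ih_{F_i}$ on each fiber over a global field. Preperiodic points have height zero, so Theorem~\ref{uniformzhang} gives an integer $D_0=D_0(\delta)$ with the following property.

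\begin{enumerate}
\item[$(*)$] If $(F,Z)$ is defined over a global field and $h_F(Z)>0$, then $Z\cap\Prep(F)$ lies on a hypersurface of degree $D_0$ not containing $Z$.
\end{enumerate}

\subsection{Passing to arbitrary fields}

\begin{lemma}\label{transfer}
Let $(F,Z)$ be as in Theorem~\ref{maninmumford}, over $\K$. Suppose every hypersurface of degree $D_0$ containing $Z\cap\Prep(F)$ contains $Z$. For every sufficiently large finitely generated subring $R\subset\K$, there is a dense open $S\subset\Spec R$ such that $h_{F_s}(Z_s)=0$ for all points $s$ of $S$ over global fields.
\end{lemma}

\begin{proof}
By linear algebra, there is a finite set $\Sigma\subset Z\cap\Prep(F)$ such that every form of degree $D_0$ vanishing on $\Sigma$ vanishes on $Z$. Take $R$ so that $F$, $Z$ and the points of $\Sigma$ are defined over it. Over a dense open $S\subset\Spec R$, the $F_i$ are morphisms, $Z$ is flat with geometrically integral fibers, and the matrix evaluating forms of degree $D_0$ at $\Sigma$ has constant rank. The kernel of this matrix then commutes with specialization. So every form of degree $D_0$ vanishing on $\Sigma_s$ vanishes on $Z_s$. Since $\Sigma_s$ consists of preperiodic points, $(*)$ gives $h_{F_s}(Z_s)=0$.
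\end{proof}

\begin{proof}[Proof of Theorem~\ref{maninmumford}]
We use induction on $\dim Z$, for all $\delta$ at once. If $Z$ has height zero, take $W_1=Z$. Suppose it does not. The vector-valued height of $Z$ is a positive multiple of the nef class $\oE$ in~\eqref{deligne}. By Lemmas~\ref{specialization} and~\ref{transfer}, the set $Z\cap\Prep(F)$ therefore lies on a hypersurface $H$ of degree $D_0$ not containing $Z$. If $Z$ is a point, this set is empty. Otherwise, B\'ezout's theorem shows that the components of $Z\cap H$ have total degree at most $\delta D_0$, and we apply the inductive hypothesis to each of them.
\end{proof}

\subsection{Rigidity of dynamical systems}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
The preperiodic points of a polarizable map are Zariski dense~\cite[Theorem 5.1]{Fak}, so (1) implies (2).

For the converse take $D=D_0(\max\{\delta,2\})$. Put $Z=(i_1,i_2)(X)$ and $F=(F_1,F_2)$, so that $Z\cap\Prep(F)$ is identified with $\Prep(f)\cap\Prep(g)$. Suppose (2) holds and (1) fails. By symmetry we may assume there is a point $y\in\Prep(f)\setminus\Prep(g)$.

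Choose $R$ and $S$ as in Lemma~\ref{transfer}, with $X$, $f$, $g$, $i_1$, $i_2$ and $y$ defined over $R$. Shrink $S$ so that $i_1$ and $i_2$ remain equivariant embeddings on every fiber. The ring $R$ is infinite, because $y$ has infinite orbit under $g$. By the Northcott property over finitely generated fields~\cite[\S5]{Car}, the vector-valued height $h_{F_2}(i_2(y))$, which is nef, is not numerically trivial. Lemma~\ref{specialization} thus provides a point $s\in S(K)$, where $K$ is a number field or a function field with finite constant field, at which this height is positive. Hence
\[
y_s\in\Prep(f_s)\setminus\Prep(g_s).
\]

On the other hand, $h_{F_s}(Z_s)=0$. This says that the invariant adelic line bundles $\oM$ of $f_s$ and $\oN$ of $g_s$ satisfy $(\oM+\oN)^{\dim X+1}=0$. By Corollary~\ref{samezeros} and the Northcott property over $K$, every $f_s$-preperiodic point in some dense open subset of $X_s$ is $g_s$-preperiodic. So $\Prep(f_s)\cap\Prep(g_s)$ is Zariski dense. The rigidity theorem~\cite[Theorem 1]{Car} now gives $\Prep(f_s)=\Prep(g_s)$, a contradiction.
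\end{proof}

\end{document}
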